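# Planar maps with bounded vertex and face degrees have counting exponent 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge7$, the number of rooted triangulations of the sphere with $m$ vertices, all of degree at most $d$, is asymptotic to $C\gamma^m m^{-5/2}$. The same law holds for planar maps with both vertex and face degrees bounded, and for hypermaps with all three degrees bounded, whenever the bounds are hyperbolic. The proof starts from a simultaneous elimination of two catalytic variables.

## 1. Introduction

A *hypermap* with $n$ darts is a triple of permutations of $\{1,\dots,n\}$ with $\sigma_1\sigma_2\sigma_3=1$ that generates a transitive group. It has at most $n+2$ cycles in total, and it is *planar* if equality holds. Give each $k$-cycle of $\sigma_i$ the weight $p_{i,k}$, and call $i$ its colour. Let $F$ be the sum of $\mathrm{weight}/n!$ over planar hypermaps.

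Maps are the case where every cycle of $\sigma_2$ has length 2. The cycles of $\sigma_1$ and $\sigma_3$ are then the vertices and faces. Loops and multiple edges are allowed.

Fix bounds $d_1,d_2,d_3$, set $p_{i,k}=0$ for $k>d_i$, and put $\chi=\frac1{d_1}+\frac1{d_2}+\frac1{d_3}-1$. If there are $n_{i,k}$ cycles of colour $i$ and length $k$, then

$$\sum_{i,k}(1-k/d_i)\,n_{i,k}=2-\chi n.\tag{1}$$

So the family is finite when $\chi>0$, and it has boundedly many cycles of non-maximal length when $\chi=0$. We treat $\chi<0$.

**Theorem.** *Let $\chi<0$, and consider one of the following families.*

- **(H)** *Hypermaps with bounds $d_1,d_2,d_3$.*
- **(M)** *Maps with vertex degrees $\le d_1$ and face degrees $\le d_3$. Here $d_2=2$ and $p_{2,1}=0$.*
- **(T)** *Triangulations with vertex degrees $\le d_1$, where $d_1\ge7$. Here $(d_2,d_3)=(2,3)$ and $p_{2,1}=p_{3,1}=p_{3,2}=0$.*

*Give all remaining weights with $k\le d_i$ arbitrary positive values. Let $q=1,2,6$ respectively. There are $C,\gamma>0$ such that the total weight of rooted objects with $qm$ darts is*

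$$(C+o(1))\,\gamma^m m^{-5/2}.$$

By the standard bijections, this also covers quadrangulations with degrees at most $d\ge5$, and Eulerian triangulations with degrees at most $2d\ge8$. We do not obtain closed forms for $C$ and $\gamma$.

### Previous results

The exponent $5/2$ goes back to Tutte and is expected for every reasonable family of planar maps. It is known when only the vertex degrees, or only the face degrees, are restricted [BC, CDK]. It is also known for certain triangulations with *lower* bounds on degrees [B]. For upper bounds, the flat case of triangulations with degrees at most 6 was solved by Thurston and Engel–Smillie [T, ES]. There the growth is polynomial.

Controlling both kinds of degree is the "dually weighted graph" problem. Kazakov, Staudacher and Wynter [KSW] treated it by non-rigorous saddle-point methods. They found the pure gravity exponent for one special family of weights with unbounded degrees; see also [KL].

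Rossi [R] related $F$ to the Gromov–Witten potential of an orbifold line, which is determined by the WDVV equations [IST]. Those papers give no asymptotics for $\chi<0$. Asymptotics were derived from the WDVV equation of $\mathbb P^2$ in [GT, GTX].

To my knowledge, the theorem was not previously known for any finite bounds with $\chi<0$.

### Method

Baillard, Carrance and Eynard [BCE] compute a mixed-boundary series in two ways. They then eliminate two catalytic variables simultaneously and symmetrically, which leaves a finite polynomial system. Their vertex degrees are uncontrolled, so they can compare their equation with a known spectral curve. We have no known curve, so we compare three unknown curves, one per colour, with each other (Section 2). This again leaves a finite system (Section 3).

That system is a form of Dubrovin's Frobenius structure [D], as [R] would predict, and we derive it directly. The main new work is in Sections 4–6, where positivity determines its singularity.

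## 2. Eliminating two catalytic variables

In this section degrees are unbounded. Series are formal, graded by $\deg p_{i,k}=k$. Add a variable $p_0$, write $e=\partial/\partial p_0$ and $\partial_{i,k}=\partial/\partial p_{i,k}$, and put

$$h_i(x)=p_0+\sum_{k\ge1}p_{i,k}x^k+\sum_{k\ge1}f_{i,k}x^{-k},\qquad f_{i,k}=k\,\partial_{i,k}F.$$

A dot denotes $x\,\partial_x$, and $\langle\cdot\rangle$ is the constant term in $x$. We often omit the colour. The notation $\sum\langle\cdot\rangle$ means a sum over the three colours.

**Lemma 1.** *$I_m:=\langle h_i^m\rangle$ does not depend on $i$.*

*Proof.* We may take $p_0=0$. Let $R_{kl}$ count planar hypermaps with a root dart $o$ whose $\sigma_1$- and $\sigma_2$-cycles have lengths $k,l$ and carry no weight.

With the same conventions, count transitive factorizations $\sigma_1\tau\sigma_2\sigma_3=1$, where $\tau=(o\,o')$ and the $\sigma_i$ have $n+3$ cycles in total. Absorb $\tau$ into $\sigma_1$. If two cycles merge, we get one planar hypermap, and $k$ determines $o'$. If the root cycle splits, there are $n+4$ cycles, so we get two planar hypermaps rooted at $o$ and $o'$. Absorbing $\tau$ into $\sigma_2$ gives a second expression. Hence

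$$\sum_m p_{1,m}R_{k+m,l}+\sum_{m<k}f_{1,m}R_{k-m,l}=\sum_m p_{2,m}R_{k,l+m}+\sum_{m<l}f_{2,m}R_{k,l-m}.$$

Equivalently, $(h_1(x)-h_2(y))\sum R_{kl}x^{-k}y^{-l}$ has no term that is negative in both catalytic variables.

To eliminate both variables, let $J_i=([x^{l-k}]h_i)_{k,l\ge1}$. The equation reads $J_1R=RJ_2^{T}$, and we also have $f_1=Rp_2$ and $f_2=R^Tp_1$. Therefore

$$p_1^TJ_1^mf_1=p_1^TR(J_2^T)^mp_2=p_2^TJ_2^mf_2 .$$

These quantities count positive excursions of walks with step series $h_i$. The cycle lemma gives

$$1-\sum_{m\ge0}z^{m+2}p_i^TJ_i^mf_i=\exp\Big(-\sum_{m\ge1}\langle h_i^m\rangle z^m/m\Big).$$

This proves the claim for colours 1 and 2, and cyclic symmetry gives colour 3. ∎

The $I_m$ are classical limits of known commuting operators on symmetric functions [NS].

Let $\mathcal T_0$ be the span of the $\partial_{i,k}$, and let $\mathcal T$ be the span of $\mathcal T_0$ and $e$. For $X\in\mathcal T_0$, define $\varphi_X$ in each colour by $\dot\varphi_X=Xh$ and $\langle\varphi_X\rangle=0$. For constant vector fields put $\varphi_{XY}=Y\varphi_X$.

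A triple $A=(A_i)$ of Laurent series with equal constant terms has the form $Zh$, for a vector field $Z$, if and only if

$$\sum\langle A\varphi_Y\rangle=0\quad\text{for all }Y\in\mathcal T_0.\tag{2}$$

Indeed, define $Z$ by the coefficients of the nonnegative powers in $A$. For $Y=\partial_{i,k}$, the left side of (2) equals $k^{-1}[x^{-k}](A_i-Zh_i)$.

**Lemma 2.** *For constant $X,Y,Z\in\mathcal T_0$ there are vector fields $X^\times$, $X^+$ and $X\circ Y$ with*

$$X^\times h=h\,Xh,\qquad X^+h=\dot h\,\varphi_X,\qquad (X\circ Y)h=Xh\,Yh-\dot h\,\varphi_{XY}.$$

*Moreover $F'''(X^\times,Y,Z)=F'''(X,Y^\times,Z)$.*

*Proof.* We first show that the tensor $S(X,Y)=\sum\langle h\,Xh\,\varphi_Y\rangle$ vanishes. By (2) we may take $p_0=0$.

Let $(\epsilon_1,\epsilon_2,\epsilon_3)=(-1,0,1)$. By Lemma 1 and (2), there are vector fields $K_m$ with $K_mh_i=\epsilon_i\,x\partial_x(h_i^m)$. Lemma 1 and integration by parts give $S(K_m,\cdot)=S(\cdot,K_m)=0$.

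The Lie derivative along $K_m$ sends $Xh$ to $\epsilon\,x\partial_x(mh^{m-1}Xh)$, and $\varphi_Y$ to $\epsilon(mh^{m-1}\dot\varphi_Y-YI_m)$. Thus

$$(\mathcal L_{K_m}S)(X,Y)=\sum\epsilon\,\big\langle x\partial_x(mh^mXh\,\varphi_Y)-h\,Xh\,YI_m\big\rangle=-\tfrac12XI_2\,YI_m\sum\epsilon=0 .$$

Let $\mathfrak a^j$ consist of the series of order at least $j$ in the variables $p_{3,k}$, $k\ge2$. Modulo $\mathfrak a$ we have $F=\sum_k p_{1,k}p_{2,k}p_{3,1}^k/k$, so $h_2(x)=h_1(p_{3,1}/x)$.

Suppose $X,Y$ have colours 1 or 2. Modulo $\mathfrak a$, the first two summands of $S(X,Y)$ cancel, and the third is the constant term of a series $O(x^{-1})$. Also, modulo $\mathfrak a$,

$$K_mp_{3,m}=m\,p_{3,1}^m,\qquad K_mp_{3,k}=0\quad(k>m).$$

Since $K_m$ lies in both kernels of $S$, this triangularity puts all coefficients of $S$ in $\mathfrak a$.

If all coefficients lie in $\mathfrak a^j$, then $\mathcal L_{K_m}S=0$ and the same triangularity put their $p_{3,m}$-derivatives in $\mathfrak a^j$. So the coefficients lie in $\mathfrak a^{j+1}$. Hence $S=0$.

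Criterion (2) now gives $X^\times$. It also gives $X^+$, because $\sum\langle\dot h\varphi_X\varphi_Y\rangle=-S(X,Y)-S(Y,X)$. Differentiating $S(X,Y)=0$ along $Z$ yields

$$\sum\big\langle(Xh\,Zh-\dot h\varphi_{XZ})\varphi_Y\big\rangle=F'''(X^\times,Y,Z)-F'''(X,Y^\times,Z).$$

This tensor is symmetric in $X,Z$ and antisymmetric in $X,Y$, so it is zero. That proves the remaining claims. In each use of (2), the constant terms are derivatives of $\pm I_2/2$, so they are equal. ∎

## 3. A finite system

After differentiating, specialize to $p_{i,k}=0$ for $k>d_i$ and $p_{2,d_2}=p_{3,d_3}=1$. The normalization only multiplies weights by an exponential in $n$.

Put $b=p_{1,d_1}$. Let $w$ list the $N=d_1+d_2+d_3-1$ remaining variables, including $p_0$, and let $V$ be the span of their coordinate fields. The *2-jet* is $(w,F',F'')$, with derivatives taken in $V$. From now on, elements of $\mathcal T$ are finite linear combinations, and the operations of Lemma 2 are extended linearly over functions of $w$.

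Put $D_i=\sum_kkp_{i,k}\partial_{i,k}$, $D=D_1$ and $G_i=D_i-D_1$. Each $D_i$ counts darts in $F$, so $G_ih_j=(\delta_{ij}-\delta_{1j})\dot h_j$. Define $e\circ Y=Y$ and

$$e^\times=p_0e+\sum_{i,k}p_{i,k}\partial_{i,k}-D.$$

Planarity gives $e^\times h_i=h_i-\delta_{i1}\dot h_i$.

Expanding $1/\dot h$ in powers of $x^{-1}$, set

$$\eta(X,Y)=\sum\langle Xh\,Yh/\dot h\rangle,\qquad\Theta(X,Y,Z)=\sum\langle Xh\,Yh\,Zh/\dot h\rangle .$$

Let $\mathcal N$ be spanned by $G_2,G_3$ and all $X^+$. It lies in the radical of $\eta$, by (2). Reducing degrees in $x$ shows that $\mathcal T=V+\mathcal N$.

On $V$, the form $\eta$ consists of three anti-triangular Hankel blocks. Direct multiplication gives its inverse:

$$\eta^{-1}(\psi,\psi)=\sum_i\sum_{k,l}(k+l)\,p_{i,k+l}\,\psi_{i,k}\psi_{i,l}.\tag{3}$$

Here $\psi_{i,k}=\psi(\partial_{i,k})$ and $k,l\ge1$, except that colour 1 also has the index 0, with $\psi_{1,0}=\psi(e)$. Thus $\mathcal N$ is the radical, and $V\cong\mathcal T/\mathcal N$.

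The expressions

$$\eta(X^\times,Y)=\sum\langle h\,Xh\,Yh/\dot h\rangle-Xp_0\,Yp_0,\qquad\eta(X\circ Y,Z)=(F'''+\Theta)(X,Y,Z)\tag{4}$$

are symmetric. So $X\mapsto X^\times$ and $Y\mapsto X\circ Y$ induce self-adjoint operators $U$ and $P_X$ on $V$, with $P_Xe=X$. Counting powers of $x$ shows that $U$ and $\Theta|_V$ are polynomial in the 2-jet and $1/b$.

The last assertion of Lemma 2 gives

$$[P_X,U]=0.\tag{5}$$

It suffices to check this on $\mathcal T_0$, which generically maps onto $V$ because $\partial_{1,1}^+$ has a nonzero $e$-component.

Let $x_{i,j}(\lambda)$, $1\le j\le d_i$, be the Puiseux roots of $h_i(x)=\lambda$ at infinity. Put

$$\ell_{i,j}=\log x_{i,j},\qquad g=\log\lambda-\sum_{m\ge1}\frac{I_m}{m\lambda^m}.$$

At fixed $\lambda$ we have $X\ell_{i,j}=-(Xh/\dot h)(x_{i,j})$. We use this as the definition for all $X\in\mathcal T$. The residue formula

$$[\lambda^{-1}]\sum_jA(x_{i,j})/\dot h(x_{i,j})=\langle A\rangle$$

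and Lemma 1 give

$$\sum_j\ell_{i,j}+\log p_{i,d_i}=g+\text{constant}.\tag{6}$$

**Lemma 3.** *There are matrices $M,\Gamma_X$, polynomial in $w$ and $1/b$, such that each row vector $\xi=d\ell_{i,j}|_V$ satisfies*

$$\partial_\lambda\xi\,(\lambda-U)=\xi(M-1),\qquad\partial_X\xi=-\partial_\lambda\xi\,P_X-\xi\Gamma_X.\tag{7}$$

*The matrix $M$ is triangular, with eigenvalues in $[0,1]$. For $X,Y\in V$,*

$$\eta(X,(\lambda-U)^{-1}Y)=\sum_{i,j}X\ell_{i,j}\,Y\ell_{i,j}-Xg\,Yg-\frac{Xb\,Yb}{d_1b^2}.\tag{8}$$

*Proof.* Division by $\dot h$ gives, modulo $G_2$ and $G_3$,

$$X^\times=UX+(MX)^+,\qquad X\circ Y=P_XY+(\Gamma_XY)^+.$$

Here $MX,\Gamma_XY\in V\cap\mathcal T_0$, $Me=0$, and $M\partial_{i,k}=(k/d_i)\partial_{i,k}+\text{lower terms}$.

Each $G_i\ell$ is constant, and so is $X^\times\ell-\lambda X\ell$. The chain rule gives $\partial_\lambda(X^+\ell)=X\ell$ and $XY\ell=-\partial_\lambda((X\circ Y)\ell)$. These relations prove (7).

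For (8), put $B(X,Y)=\sum X\ell\,Y\ell-Xg\,Yg$ on $\mathcal T$. Its coefficient of $\lambda^{-1}$ is $\eta$. Also $B(X^\times,Y)-\lambda B(X,Y)$ is a polynomial in $\lambda$: it is zero for $X\in\mathcal T_0$, and it equals $\sum_jY\ell_{1,j}-Yg$ for $X=e$. So the coefficient of $\lambda^{-m-1}$ in $B$ is $\eta(U^mX,Y)$. On $V$, the polynomial part of $B$ is $Xb\,Yb/(d_1b^2)$. ∎

**The vector $e$ is generically cyclic for $U$.** In (8), take $X=Y=e$ and $p_0=0$. Replace $p_{1,k}$ by $t^kp_{1,k}$, rescale $x$ in $h_1$, and let $t\to0$. Each $h_i$ becomes the polynomial $\sum_kp_{i,k}x^k$.

The right side of (8) then has leading pole $2\lambda^{-2}$ at zero. Generically it also has simple poles at $\sum(d_i-1)$ distinct critical values. It therefore has degree $N$ as a rational function, so the Hankel determinant $\det(\eta(U^ke,U^le))_{0\le k,l<N}$ is nonzero.

Consequently $P_X(U^ke)=U^kX$ determines $P_X$, and (4) expresses $F'''$ rationally in the 2-jet. This is the closed finite system.

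**Lemma 4.** *Consider a point with $b\neq0$ to which $F$ has been analytically continued. Let $u$ be a simple eigenvalue of $U$, with $\psi U=u\psi$, $\eta^{-1}(\psi,\psi)=1$ and $\psi(e)\neq0$. Put $v=\eta^{-1}\psi$ and $\pi=\psi(e)v$.*

1. *$P_\pi X=\psi(X)v$, and $\partial_\pi F''=\psi\otimes\psi-\Theta(\cdot,\cdot,\pi)$.*
2. *$\pi u=1$, and $\det(\lambda-U)/(\lambda-u)$ is constant along $\pi$.*
3. *$\psi(M-1)v=-\frac12$. The first equation of (7) has a unique local solution $(\lambda-u)^{-1/2}\Phi(\lambda)$ with $\Phi$ holomorphic and $\Phi(u)=\psi$.*

*Proof.* By (5), $P_Xv$ is a multiple of $v$. Pairing with $e$ identifies the multiple as $\psi(X)/\psi(e)$. Together with (4), this gives part 1.

By (6) and (8), the form $\eta(\lambda-U)^{-1}$ is a linear combination of tensor squares of solutions of (7). Put $Q=\det(\lambda-U)$ and $A=(M-1)(\lambda-U)^{-1}$. Taking logarithmic derivatives of its determinant gives

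$$\partial_\lambda\log Q=-2\operatorname{tr}A,\qquad\partial_X\log Q=2\operatorname{tr}(AP_X).$$

Terms constant in $\lambda$ cancel, as one sees at $\lambda=\infty$. These are rational identities, so they survive analytic continuation.

The residue of the first identity at $u$ gives $\psi(M-1)v=-\frac12$. The second then gives $\partial_\pi\log Q=-1/(\lambda-u)$, which is part 2. The singularity at $u$ is Fuchsian with exponents $-\frac12,0,\dots,0$, which gives part 3. ∎

## 4. Positive weights

Assume $\chi<0$, so that every $d_i\ge2$. Let $\mathcal D$ be the interior of the set where $F$ converges absolutely. Let $\mathcal D_+$ be its part with $p_0=0$ and all weights positive. A nonzero $p_0$ merely translates $\lambda$. The letters $c,C$ denote positive constants that may change.

Write $\xi=\sum_s\xi_s\lambda^{-s}$. The terms with $s\le1$ do not involve $F$. For $s>1$, equation (7) gives

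$$\xi_s(M+s-1)=(s-1)\xi_{s-1}U.$$

So the $\xi_s$ are polynomials in the 2-jet and $b^{\pm1/d_1}$, and they grow at most exponentially. Series inversion then shows that on $\mathcal D_+$ the series $h_i$ and $Xh_i$ converge for large $x$.

Let $a_i$ minimize $h_i$ on $(0,\infty)$. The classical formula for the spectral radius of a random walk on $\mathbb Z$ gives

$$u:=\lim I_m^{1/m}=h_i(a_i).$$

(The upper bound $I_m\le h_i(a_i)^m$ is immediate. For the lower bound, truncate $h_i$, tilt to mean zero and use the local limit theorem.)

The function $\log u$ is convex in the logarithms of the weights, since each $\log I_m$ is. So $u$ is locally Lipschitz and differentiable almost everywhere.

For real $\lambda>u$, label the roots so that $x_{i,1}>a_i$ is the positive one, and define

$$\mathcal Y(\lambda)=\ell_{1,1}+\ell_{2,1}+\ell_{3,1}-g .$$

This function is jointly analytic in $(\lambda,w)$. To see this, fix $x>a_i(w)$. For $w'$ slightly larger than $w$ we have $a_i(w')<x$. Otherwise $u(w')\ge h_i(x;w)>u(w)$, contradicting continuity. So $h_i(x;w')$ converges.

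**Lemma 5.** *Where $u$ is differentiable, there is a linear form $\nu$ on $\mathcal T$, vanishing on $\mathcal N$, with*

$$\nu|_V=du,\qquad\nu(e)=1,\qquad\nu_{i,k}\ge0,\qquad\nu(X^\times)=u\,\nu(X).$$

*Proof.* Temporarily take $p_0=1$, so that $I_m$ becomes $\tilde I_m=\sum_j\binom mjI_j$. In this sum $j/m$ concentrates at $u/(1+u)$. The ratio $\tilde I_{m-1}/\tilde I_m$ is the mean of $1-j/m$, so it tends to $1/(1+u)$.

Put $\omega_m(X)=\langle h^mXh\rangle=X\tilde I_{m+1}/(m+1)$. Gradients of convergent convex functions converge at differentiability points of the limit. So $\omega_m/\tilde I_m\to du$ on $V$. Furthermore,

$$\omega_m(G_i)=0,\qquad\omega_m(X^+)=-\frac{\omega_{m+1}(X)}{m+1},\qquad\omega_m(X^\times)=\omega_{m+1}(X).$$

By induction on degree, $\nu=\lim\omega_m/\tilde I_m$ exists on all of $\mathcal T$. Translating back to $p_0=0$ gives the stated properties. ∎

Normalize $\psi=\nu/\sqrt{\eta^{-1}(\nu,\nu)}$, and put $v=\eta^{-1}\psi$.

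Call a subset of $\mathcal D_+$ *tame* if on it $w$ and $u$ are bounded, while $b,p_{1,1},p_{1,2},f_{1,2}$ and all $f_{i,1}$ are bounded away from zero. Compact subsets are tame. On a tame set, $a_i\asymp1$.

**Lemma 6.** *The following hold uniformly at the differentiability points of $u$ in a tame set.*

1. *$\psi_{i,k}\asymp1$ for $1\le k\le d_i$, and $0<\psi(e)\le C$. The 2-jet is bounded.*
2. *There are $\varepsilon>0$ and a bounded holomorphic $\Phi$ on $|\lambda-u|<\varepsilon$, with $\Phi(u)=\psi$, such that*

$$d\mathcal Y=-\sqrt2\,(\lambda-u)^{-1/2}\,\Phi(\lambda)\qquad(u<\lambda<u+\varepsilon).$$

*Proof.* **Part 1.** All components of $\partial_{i,k}^\times$ are nonnegative. So, in each colour,

$$u\psi_k\ge\sum_{l\ge1}\big([x^{l-k}]h\big)\psi_l,\qquad u\psi_1\ge f_1\psi(e).\tag{9}$$

The steps $+d$ and $-1$ make $\psi_1,\dots,\psi_d$ comparable. The relations $\psi(G_i)=0$ compare different colours. Then (3) gives the bounds on $\psi$.

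Consider the walk $S$ with step probabilities $a^k[x^k]h/u$. It has nonnegative drift and jumps at most $d$ upwards. Apply optional stopping to $\max(S,0)$. Starting from 1, the walk reaches $[k,\infty)$ before $(-\infty,0]$ with probability at least $1/(k+d)$. Using steps $-1$, it therefore hits $k$ before $(-\infty,0]$ with probability at least $c/k$.

By (9), $\psi_ka^{-k}$ is superharmonic for the killed walk. Hence $\psi_k\le Cka^k$.

For $1\le l<d_{i'}$, the component of $\partial_{i,k}^\times$ along $\partial_{i',d_{i'}-l}$ is at least $p_{i',d_{i'}}\partial_{i,k}f_{i',l}$. Therefore

$$\partial_{i,k}\partial_{i',l}F\le Cka_i^k.$$

Also $f_{i,k}\le ua_i^k$. The remaining direction $\partial/\partial b$ is controlled by $e^\times h_i=h_i-\delta_{i1}\dot h_i$, because $\chi\ne0$ and

$$e^\times=\sum_{i,k}(1-k/d_i)p_{i,k}\partial_{i,k}+\chi D+G_2/d_2+G_3/d_3.$$

Thus the 2-jet is bounded, and $h$ and $Xh$ (for $X\in V$) are uniformly bounded on compact subsets of $|x|/a>1$. The same holds for $vh/\dot h$. Indeed, the identity $\eta(v,\partial_{i,k})=\psi_{i,k}$ says that its coefficient of $x^{-k}$ is $\psi_{i,k}$.

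**Part 2.** Let $u<\lambda\le u+1$. By Rouché's theorem, $h(x)=\lambda$ has $d$ roots in $|x|>a$. All have modulus at least $x_1$, and $x_1$ is simple.

Tilt the walk at $x_1$, start it at 0, and let $H$ be its first positive position. Each value $1,\dots,d$ of $H$ has probability at least $c$. Optional stopping gives $\mathbb E(x/x_1)^H=1$ at every root $x$. By compactness, the other roots satisfy $|x|\ge(1+2c')x_1$ for a uniform $c'>0$.

Letting $\lambda\downarrow u$ shows that $h-u$ has no zeros in $a<|x|<(1+2c')a$. By normality and Hurwitz's theorem, $|h-u|\ge c$ on $|x|=(1+c')a$.

Now let $A$ be any of $Xh$, $vh$ or $Xh\,vh/\dot h$. Then

$$\sum_{j\ge2}\frac{A(x_j)}{\dot h(x_j)}=\frac1{2\pi\mathrm i}\oint\frac{A(x)\,dx}{x(h(x)-\lambda)},\tag{10}$$

where the contour bounds an annulus $(1+c')a<|x|<C$. So these sums are holomorphic and bounded on a disc of uniform radius about $u$.

Put $o_i=g-\ell_{i,1}$, so that $\mathcal Y=2g-\sum o_i$. Completing the square gives

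$$\sum_i(d\ell_{i,1})^2-(dg)^2=\tfrac12(d\mathcal Y)^2+\sum_i(do_i)^2-\tfrac12\Big(\sum_ido_i\Big)^2.$$

Identity (8) continues meromorphically to $|\lambda|>u$. Take $Y=v$ there, and use (6) and (10). We obtain

$$\tfrac12\,X\mathcal Y\;v\mathcal Y=\frac{\psi(X)}{\lambda-u}+\text{a bounded holomorphic function}.$$

First take $X=v$ and extract a square root on a smaller uniform disc. Then divide by $v\mathcal Y$. This gives part 2 up to sign. The sign is fixed because $-e\mathcal Y=\mathcal Y'=2g'-\sum o_i'$ is bounded below, while $\psi(e)>0$. ∎

**Lemma 7.** *On $\mathcal D_+$ we have $u^{|\chi|}\le Cb^{-1/d_1}$.*

*Proof.* By Lemmas 5 and 6, the locally Lipschitz function $w\mapsto\mathcal Y(u(w)+\varepsilon;w)$ has gradient $O(\sqrt\varepsilon)$ almost everywhere, locally uniformly. So $\mathcal Y(u+)$ is constant on the connected set $\mathcal D_+$.

For $a\le x\le x_1$, the value $g(\lambda)$ is the mean of $\log|\lambda-h(x\zeta)|$ over $|\zeta|=1$. Take $x=a$ and use

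$$\operatorname{Re}(\lambda-h(a\zeta))\ge\sum_{k\neq0}a^k([x^k]h)(1-\operatorname{Re}\zeta^k).$$

The mean of $\log(1-\operatorname{Re}\zeta^k)$ is $-\log2$, so Jensen's inequality gives $g\ge\log(u/2)$. Since $p_{i,d_i}a_i^{d_i}\le u$, we conclude that

$$\mathcal Y(u+)\le\chi\log u-d_1^{-1}\log b+\log2 .\qquad∎$$

The next lemma will exclude higher-order critical behaviour.

**Lemma 8.** *On a tame set, $(\mathcal Y'/g')'\le-c$ for $u<\lambda<u+1$.*

*Proof.* For each colour, write $g=g_i(\theta)$, where $\lambda=h_i(\mathrm e^\theta)$ and $\theta>\log a_i$. On $\mathbb Z/L\mathbb Z$, give the directed edge $y\to y+k$ the weight $\mathrm e^{k\theta}[x^k]h_i$. By the matrix-tree theorem, the total weight of spanning trees directed towards an arbitrary root is

$$\mathcal Z_L(\theta)=\prod_{\zeta^L=1,\ \zeta\ne1}\big(h_i(\mathrm e^\theta)-h_i(\mathrm e^\theta\zeta)\big).$$

After division by $1-\zeta$, the factor is continuous and nonzero on the unit circle. So $L^{-1}\log\mathcal Z_L\to g_i$. The second derivative of $\log\mathcal Z_L$ is the variance of the sum of the steps $k$ in the random tree. Hence $g_i$ is convex.

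For colour 1, the steps $\pm1,\pm2$ have weights bounded below. Choose $\lfloor L/3\rfloor$ disjoint blocks of three consecutive vertices. Call a block *closed* if two of its vertices point inside it by such steps.

Any tree can be modified to close a given block. Keep the vertex of the block nearest to the root, and redirect the other two towards it by unit steps. The preimages of a resulting tree have total weight at most $C$ times its weight. So each block is closed with probability at least $c$.

Condition on the closed blocks, their exit vertices and all other edges. The interiors of the closed blocks are then independent. Each has two possible step sums whose probabilities are bounded below: $2,3$ or $0,1$ or $-2,-3$, according to the exit vertex. The variance is therefore at least $cL$, and $g_1''\ge c$.

Finally, $\mathcal Y'/g'=\sum_i1/g_i'-1$. Convexity and the behaviour at infinity give $0<g_1'\le d_1$. Also $d\theta/d\lambda\ge1/(d_1\lambda)$ in colour 1. The claim follows. ∎

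## 5. The critical point

Fix weights as in the theorem. Let $w(t)$ be obtained by replacing $p_{1,k}$ with $t^kp_{1,k}$. Put

$$\rho=\sup\{t:w(t)\in\mathcal D\},\qquad w_*=w(\rho).$$

There are at most exponentially many rooted planar hypermaps, so $\rho>0$. Lemma 7 and $2DF=I_2\le u^2$ give $\rho<\infty$.

The part of $\mathcal D_+$ near $w_*$ is tame. Lemma 7 bounds $u$, and small examples bound the required $f_{i,k}$ below. For (T), use the cycle types $(411,222,33)$, $(222,222,33)$, $(21,21,3)$ and $(31,22,31)$. For (H) and (M), examples with at most two darts suffice.

Choose $t_r\uparrow\rho$ and points $w_r=w(t_r)+o(\rho-t_r)$ in $\mathcal D_+$ at which $u$ is differentiable and $e$ is cyclic. Cyclicity and $\eta(v,v)\ne0$ make $u$ a simple eigenvalue. By continuity, $u$ agrees near $w_r$ with an analytic eigenvalue branch.

By Lemma 6 and Montel's theorem, we may assume that the 2-jets, $u$ and $\Phi$ converge. Denote limits by a star. Fix a small closed disc $\Delta$ about $u_*$ with no eigenvalue of $U_*$ on its boundary. Fatou's lemma gives $D^2F(w_*)<\infty$.

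Write $\Phi_e$ for the $e$-component of $\Phi$. We claim that

$$\psi_*(e)=0\quad\Longrightarrow\quad\Phi_{*,e}'(u_*)<0.\tag{11}$$

Indeed, $\mathcal Y'=\sqrt2(\lambda-u)^{-1/2}\Phi_e$ and $g'\ge1/\lambda$. Integrate Lemma 8 from $\lambda_1$ to $\lambda$, let $r\to\infty$, and then let $\lambda_1\downarrow u_*$. This gives $\Phi_{*,e}(\lambda)\le-c(\lambda-u_*)^{3/2}$, which implies (11).

### Continuation to a cone

**Lemma 9.** *There is an open convex cone $\mathcal C$, containing $-v_*$ and the vector $-D$ at $w_*$, with the following property. On the intersection $\Omega$ of $w_*+\mathcal C$ with a small ball about $w_*$, the series $F$ has a holomorphic continuation whose 2-jet is continuous at $w_*$.*

*Proof.* Group hypermaps by their *core* $\kappa$, which belongs to the family under consideration.

- In (H), each hypermap is its own core.
- In (M), delete the dangling half-edges, that is, the fixed points of $\sigma_2$.
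- In (T), regard the cycles of $\sigma_3$ as vertices. Delete dangling half-edges, prune trees and erase vertices of degree 2. This leaves a cubic map.

Only finitely many hypermaps have no core. Every other one is obtained by decorating the corners or edges of its core. The degree bounds allow finitely many decorations, and each nontrivial one carries a weight that vanishes at $w_*$. Decorations interact only through the degrees of shared vertices or faces. Hence

$$F=\text{polynomial}+\sum_\kappa Z_\kappa/|\mathrm{Aut}\,\kappa|,$$

where $Z_\kappa$ is the weight of $\kappa$ times a polymer partition function. The polymers are connected sets of decorated sites.

We use the standard cluster expansion [KP]. Suppose the polymers are connected sets in a bounded-degree graph with $O(n)$ sites, and a polymer of size $j$ has weight of modulus at most $\varepsilon^j$, with $\varepsilon$ small. Then the partition function has a holomorphic logarithm of size $O(n)$.

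This applies on a fixed polydisc about $w_*$. For a core with $n$ darts it gives

$$Z_\kappa(w_*+z)=Z_\kappa(w_*)\exp\big(nL_\kappa(z)+O(n|z|^2)\big).$$

The linear forms $L_\kappa$ have bounded nonnegative coefficients, and $L_\kappa(D)=1$. By (3), $v_*$ is nonnegative, and its components along $\partial_{i,k}$ with $k<d_i$ are positive. So (1) gives $L_\kappa(v_*)\ge c$.

Let $\mathcal C$ be the interior of $\{z:\operatorname{Re}L_\kappa(z)\le-\varepsilon|z|\text{ for all }\kappa\}$, with $\varepsilon$ small. On $\Omega$ we have $|Z_\kappa|\le Z_\kappa(w_*)$, and the first two derivatives of $Z_\kappa$ are $O(n^2Z_\kappa(w_*))$. Since $D^2F(w_*)<\infty$, dominated convergence finishes the proof. ∎

### A flow through the critical point

A *state* is a tuple $(w,F',F'',u,\Phi)$, where $\Phi$ is a $V^*$-valued function, continuous on $\Delta$ and holomorphic inside. States form a Banach space. From a state define $\psi=\Phi(u)$, $v=\eta^{-1}\psi$, $\pi=\psi(e)v$ and

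$$E(\lambda)=\tfrac12\Phi(\lambda)+\big(\Phi(\lambda)(M-1)v\big)\psi .$$

Near the limit state, the following is a holomorphic differential equation:

$$\begin{gathered}\frac{dw}{d\tau}=\pi,\qquad\frac{dF'}{d\tau}=F''\pi,\qquad\frac{dF''}{d\tau}=\psi\otimes\psi-\Theta(\cdot,\cdot,\pi),\\ \frac{du}{d\tau}=1,\qquad\frac{d\Phi}{d\tau}=-\frac{E(\lambda)-E(u)}{\lambda-u}-\Phi\Gamma_\pi .\end{gathered}\tag{12}$$

Its flow exists for a uniform time, and along it

$$\frac{d}{d\tau}\psi(e)=\tfrac12\Phi_e'(u)+O(\psi(e)).\tag{13}$$

Call a state over $w\in\Omega$ *genuine* if three conditions hold:

- its 2-jet is that of $F$ at $w$;
- $\psi U=u\psi$ and $\eta^{-1}(\psi,\psi)=1$;
- $(\lambda-u)^{-1/2}\Phi$ solves the first equation of (7).

These conditions are analytic.

**Step 1: holomorphic families.** Suppose a genuine state has $u$ simple and no eigenvalue on $\partial\Delta$. For $w$ in a small ball, continue $(u,\psi)$ holomorphically and take the local solution $\Phi$ of Lemma 4. Continue it along a fixed path to $\partial\Delta$, and then once around $\partial\Delta$.

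This defines a holomorphic map from the ball to a space of continuous functions. Wherever a genuine state with this $(u,\psi)$ exists, the value lies in the closed subspace of boundary values of holomorphic functions. If that happens on a real or complex open subset, the identity theorem gives a holomorphic family $\mathsf S(w)$ of genuine states on the whole ball.

By Lemma 6, this applies near $w_r$ for large $r$. Lemma 4 and (7), applied to $d\mathcal Y$, show that (12) is tangent to this family.

**Step 2: flowing backwards.** Put $\mu=0$ if $\psi_*(e)>0$, and $\mu=1$ otherwise. Run (12) backwards from $\mathsf S(w_r)$ for times $0\le s\le s_0$, with $s_0$ small and fixed.

By (11) and (13), $\psi(e)$ stays positive. Also $v$ stays near $v_*$. So the orbit stays over $\Omega$. By analyticity in $s$, its states are genuine and $\det(\lambda-U)/(\lambda-u)$ is constant along it.

The backward orbit of the limit state has $\psi(e)\asymp s^\mu$. Its base point $\bar w(s)$ is the centre of a ball of radius $cs^{\mu+1}$ in $\Omega$. Its states are therefore genuine for $s>0$. The other eigenvalues do not move, so after shrinking $s_0$ the eigenvalue $u=u_*-s$ is simple. Lemma 9 and Cauchy's estimate, applied to $F''-F''_*$, give

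$$L(s):=1+\|F'''(\bar w(s))\|=o(s^{-\mu-1}).\tag{14}$$

The backward flow maps a neighbourhood of $w_r$ to $w$-space. Its Jacobian at $w_r$ is analytic in $s$ and equals 1 at $s=0$. Avoiding countably many values of $s_0$, we may assume it is nonzero at $s_0$ for all $r$.

We thus obtain genuine states over open sets that approach $\bar w(s_0)$. Step 1 gives a holomorphic family $\mathsf S$ near $\bar w(s_0)$, to which (12) is again tangent.

Let $\Psi_\tau(w)$ be the base point reached from $\mathsf S(w)$ after forward time $\tau$. It is holomorphic up to and beyond $\tau=s_0$. For $0\le\tau<s_0$ and $w$ close to $\bar w(s_0)$, the identity theorem shows that these states are genuine. So $\Psi_\tau$ is then the flow of the vector field $\pi$ of Lemma 4.

**Step 3: the Jacobian.** We claim that

$$J(s)=\det d\Psi_{s_0-s}(\bar w(s_0))$$

vanishes to order exactly $\mu$ at $s=0$.

Write $P(X,Y)=P_XY$. By (4), the fourth derivatives of $F$ cancel in $(\partial_YP)(X,Z)-(\partial_XP)(Y,Z)$, so this tensor is $O(L)$.

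Let $Y$ be a constant unit vector with $\psi(Y)=0$ at $\bar w(s)$. Differentiate $P(\pi,\pi)=\pi$ along $Y$, and $P(\pi,Y)=\psi(Y)v$ along $\pi$. Modulo $v$, the two results give

$$\partial_Y\pi\equiv-P(\partial_\pi\pi,Y)+O(L|\pi|^2).$$

By (12), $\partial_\pi v=O(1)$. Hence

$$\partial_\pi\pi=(\pi\log\psi(e))\,\pi+O(\psi(e)).$$

Since $P(\pi,Y)=0$, it follows that $\partial_Y\pi\equiv O(L\psi(e))$ modulo $v$. Taking the trace in the decomposition $V=\mathbb Cv\oplus\ker\psi$ gives

$$\operatorname{div}\pi=\pi\log\psi(e)+O(1+L\psi(e)).$$

Liouville's formula and (14) now give $J'/J=(\mu+o(1))/s$. This proves the claim.

**Step 4: the singularity.** Let $\Psi=\Psi_{s_0}$. Suppose $\mu=0$. Then $\Psi$ is locally invertible, so $D^2F$ extends holomorphically from near the $w_r$ to a fixed neighbourhood of $w_*$. Its Taylor coefficients at $w_r$ are nonnegative. By Tonelli's theorem, the original series then converges at weights strictly larger than those of $w_*$. This contradicts the definition of $\rho$.

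So $\mu=1$. At $\bar w(s_0)$ we have $d\Psi(\pi)=0$, and $\det d\Psi$ has a simple zero in the direction $\pi$. Thus $\Psi$ is a fold: in suitable holomorphic coordinates it is $(\zeta,z)\mapsto(\zeta^2,z)$. Let $\delta(w)$ be the first target coordinate. Every holomorphic function on the source has the form $A(w)+B(w)\sqrt{\delta(w)}$, with $A,B$ holomorphic near $w_*$.

Apply this to the component $F''$ of the final state. By (12), $B(w_*)$ is a nonzero multiple of $\psi_*\otimes\psi_*$. Symmetry of third derivatives makes $B\otimes d\delta$ symmetric at $w_*$, so $d\delta$ is proportional to $\psi_*$ there. Since $\psi_*(D)>0$, the function $\delta(w(t))$ has a simple zero at $\rho$.

Now let $Y$ be a constant linear combination of $D$ and $p_{1,1}\partial_{1,1}$. In the same way we obtain a relation $(Y^2F-A)^2=B^2\delta$ near $w_r$. It extends to the intersection of $\mathcal D_+$ with a small box about $w_*$. That set is connected, since any two of its points can be joined through their coordinatewise minimum. By continuity, the relation also holds at $w(t)$ for $t<\rho$. Therefore

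$$Y^2F(w(t))=A_Y(t)+B_Y(t)\sqrt{\rho-t},\qquad |B_Y(\rho)|=c\,|\psi_*(Y)|^2,\tag{15}$$

with $A_Y,B_Y$ holomorphic at $\rho$.

## 6. Coefficients

We have not excluded other singularities on $|t|=\rho$. We avoid them by smoothing, combined with a double count modelled on Kesten's ratio argument [K].

Write $\sum^{(m)}$ for the sum over objects with $qm$ darts, with their weights at $w_*$ and the factor $1/|\mathrm{Aut}|$. Put $F_m=\sum^{(m)}1$ and $y_m=m^{7/2}F_m$. We must show that $y_m$ has a positive limit.

Choose a probability distribution $K$ on $\mathbb Z$ with $K(0)>0$, whose Fourier transform is smooth and supported in a small arc about 1. The autocorrelation of a bump function provides such a transform.

Put $z=(t/\rho)^q$. The series in (15) converge absolutely on $|z|=1$. After multiplication by the transform of $K$, each is a linear combination of $(1-z)^{1/2}$ and $(1-z)^{3/2}$ plus a $C^2$ function. Take $Y=D$ and extract Fourier coefficients. Since $K\ge0$ and $K(0)>0$, we obtain

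$$y_m=O(1),\qquad\sum_jK(j)\,y_{m-j}\longrightarrow c_0>0.\tag{16}$$

Let $n_1$ be the number of vertices of degree 1, that is, fixed points of $\sigma_1$. Choose $\beta>0$ so that $Y=p_{1,1}\partial_{1,1}-(\beta/q)D$ satisfies $\psi_*(Y)=0$. The same argument gives

$$\sum\nolimits^{(m)}(n_1-\beta m)^2=o(m^{-3/2}).\tag{17}$$

In every sufficiently large object, a vertex of degree 1 can be removed. This lowers $m$ by one and stays within the family.

- In (H), delete its dart.
- In (M), delete its edge.
- In (T), the vertex lies inside a loop. Delete the two triangles adjacent to the loop, and glue the two remaining sides together.

For an object, let $T$ be the sum of the weight ratios over all admissible inverse insertions. Two insertions that affect disjoint sets of cycles are compatible, and their ratios multiply. Only $O(m)$ pairs are not of this kind. Double counting gives

$$\sum\nolimits^{(m)}T=\sum\nolimits^{(m+1)}n_1,\qquad\sum\nolimits^{(m)}T^2\le\sum\nolimits^{(m+2)}n_1^2+O(mF_m).$$

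Cauchy–Schwarz, (16) and (17) now imply

$$y_{m+1}^2\le y_my_{m+2}+o(1).$$

So every pointwise limit of shifts $(y_{m+j})_{j\in\mathbb Z}$, as $m\to\infty$, is a bounded convex sequence on $\mathbb Z$. Such a sequence is constant, and by (16) its value is $c_0$. Hence $y_m\to c_0$.

The total weight of rooted objects at the original weights is

$$qm\,F_m\,\rho^{-qm}\sim qc_0\,\rho^{-qm}\,m^{-5/2}.$$

This proves the theorem. ∎
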